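\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\U{\mathsf U}
\def\leb{\mathrm{Leb}}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\def\home{\mathsf{home}}
\def\vbegin{\mathsf{begin}}
\def\vend{\mathsf{end}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\title{Stretched exponential emergence\\ for an open set of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least $3$, and on every closed non-orientable surface, we construct a non-empty open set of $C^r$-diffeomorphisms ($r$ large or infinite) all of whose elements have emergence at least $\exp(\epsilon^{-\beta})$ at every small scale $\epsilon$. This proves Berger's conjecture on the local typicality of super-polynomial emergence, for all notions of typicality at once. The proof rests on a renormalization operator which contracts every small perturbation.
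\end{abstract}

\section{Introduction}
\subsection{Statistics of typical dynamics}
Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$ with normalized volume $\leb$. The statistics of the orbit of $x$ are recorded by the empirical measures
\[\mathsf e_n(x)=\frac1n\sum_{t=0}^{n-1}\delta_{f^t(x)}\;.\]
If $f$ is $C^2$ and satisfies Axiom A, the theory of Sinai, Ruelle and Bowen gives finitely many measures such that, for almost every $x$, the sequence $\mathsf e_n(x)$ converges to one of them. Newhouse \cite{Ne74} showed that this fails on a locally Baire generic set. Palis \cite{Pa00} conjectured that it nevertheless holds densely, and for most parameters in families.

Berger \cite{Be16,Be17} found open sets of finitely differentiable families in which a generic family has infinitely many sinks at every parameter; see \cite{BCP,MT26} for later developments. In another direction, Takens \cite{Ta08} asked whether $\mathsf e_n(x)$ can diverge on a set of positive volume for a persistent class of systems. Building on \cite{CV01}, Kiriki and Soma \cite{KS17} obtained this behavior densely in Newhouse domains.

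In these works the wild behavior is produced by an infinite sequence of well chosen perturbations. The conclusions therefore concern dense or generic sets, of maps or of families.

\subsection{Emergence}
Let $W_1(\mu,\nu)$ be the supremum of $\int\phi\,d(\mu-\nu)$ over the $1$-Lipschitz functions $\phi\colon M\to[-1,1]$. Following \cite{Be17}, the \emph{emergence} $\mathcal E(f,\epsilon)$ is the least $N$ for which there are probability measures $\mu_1,\dots,\mu_N$ with
\[\limsup_{n\to\infty}\int_M\min_{i\le N}W_1(\mathsf e_n(x),\mu_i)\,d\leb(x)\le\epsilon\;.\]
It is \emph{super-polynomial} if $\limsup_{\epsilon\to0}\log\mathcal E(f,\epsilon)/|\log\epsilon|=\infty$.

\begin{conj}[Berger \cite{Be17}]\label{conj}
Super-polynomial emergence is typical in some non-empty open set of diffeomorphisms.
\end{conj}

The conjecture is meant to be studied for several notions of typicality. The recent survey \cite{Be26} describes what is known, and the closest results are the following.
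\begin{itemize}
\item Berger and Bochi \cite{BBo21} proved it for Baire genericity among surface diffeomorphisms, with the largest possible order of growth along a sequence of scales.
\item Berger and Turaev \cite{BT25} proved it for Kolmogorov typicality among symplectomorphisms.
\item Kiriki, Nakano and Soma \cite{KNS22}, and Berger and Biebler \cite{BBi23}, obtained stretched exponential emergence for a dense subset of the dissipative Newhouse domain, by means of wandering domains.
\end{itemize}

Our \emph{main result}, stated in section \ref{statement}, is that no map has to be excluded. There is an open set of diffeomorphisms in which \emph{every} map has stretched exponential emergence at \emph{every} small scale.

As in \cite{KNS22,BBi23}, the emergence is carried by a wandering domain. But we may not perturb the map to steer this domain, so the dynamics has to compensate by itself for an unknown perturbation. The means for this come from the theory of computation. The idea of a system which simulates a more reliable copy of itself is that of G\'acs \cite{Ga86}; see also \cite{DRS12}. We encode stacks in the plane as in \cite{Mo91}, and we use reversible computation \cite{Ben73}. The cancellation of systematic errors along Eulerian circuits is inspired by \cite{VK03}. To make the errors systematic we use additive secret sharing, as in \cite{ISW03}, and Prouhet's partitions with equal power sums.

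\section{Statement of the main Theorem}
\subsection{Machines and their perturbations}
Our examples are modeled on piecewise rational maps of finitely many copies of the plane. Put $\D=\{x\in\C:|x|\le5\}$.

\begin{defi}[Machine]
A \emph{machine} is a finite directed graph in which every edge $e$ carries a closed bidisc $D_e\subset\D^2$ with real center, a real rational map $g_e$ biholomorphic near $D_e$, and a \emph{weight} $c_e\in\{-1,0,1\}$. At each vertex, the domains $D_e$ of the outgoing edges have pairwise disjoint projections on one of the two axes. If there are several incoming edges, their images $g_e(D_e)$ are bidiscs in $\D^2$ with the same property.
\end{defi}

The \emph{lift} of a machine has vertices $(u,s)$, $s\in\Z$, and an edge from $(u,s)$ to $(u',s+c_e)$ for each edge $e\colon u\to u'$. We call $s$ the \emph{room}, and usually omit it from the notation.

An \emph{error} is a family $v=(v_e)$ of vector fields on the rectangles $D_e\cap\R^2$, indexed by the edges of the lift. It defines the perturbed maps $g_e^v=g_e\circ(\id+v_e)$. An \emph{orbit of $v$} is a path $e_0e_1\cdots$ with real points $z_t\in D_{e_t}$ such that $z_{t+1}=g^v_{e_t}(z_t)$. We put $\|v\|_r=\sup_e\max_{i\le r}\|D^iv_e\|_\infty$. If the $v_e$ extend holomorphically to the interiors of the $D_e$, then $\|v\|_\omega$ is the supremum of these extensions.

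For a path $w=e_0\cdots e_{m-1}$, let $g_w$ and $g^v_w$ be the composed maps. With the usual pull-back $g^*v=(Dg)^{-1}v\circ g$, we have $g_w^v=g_w\circ(\id+E_w(v))$ to first order in $v$, where
\[E_w(v)=\sum_{t<m}(g_{e_0\cdots e_{t-1}})^*v_{e_t}\;.\]
A change of coordinates $\id+\alpha_u$ at each vertex adds to $v$, to first order, the \emph{coboundary}
\[(d\alpha)_e=\alpha_u-g_e^*\alpha_{u'}\qquad(e\colon u\to u')\;.\]
Coboundaries telescope along paths.

\subsection{Self-simulations}
The \emph{double} $\U'$ of a machine $\U$ has vertices $(u,\varsigma)$, $\varsigma\in\{0,1\}$. Each edge $e\colon u\to u'$ gives an edge from $(u,\varsigma)$ to $(u',\varsigma+c_e\bmod2)$, with the same map and domain, and with weight $\lfloor(\varsigma+c_e)/2\rfloor$. We identify the lifts of $\U'$ and $\U$: room $s$ of $\U'$ consists of rooms $2s$ and $2s+1$ of $\U$.

\begin{defi}[Self-simulation]
A \emph{self-simulation} of $\U$ consists of a vertex $\home$ of $\U$, a real affine chart $\psi_u$ for each vertex $u$ of $\U'$, and a non-empty loop $w_e$ at $\home$ for each edge $e\colon u\to u'$ of $\U'$, with the following properties. For $0\le t<|w_e|$, the \emph{partial map} $\iota_{e,t}$ is $\psi_u$ followed by the first $t$ maps of $w_e$.
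\begin{enumerate}
\item[$(S_1)$] $g_{w_e}\circ\psi_u=\psi_{u'}\circ g_e$, and the total weight of $w_e$ is the weight of $e$.
\item[$(S_2)$] $\iota_{e,t}$ sends $D_e$ into the interior of the domain of the next edge of $w_e$, and $\|D\iota_{e,t}\|\le1/2$ on $D_e$.
\item[$(S_3)$] If $w_e$ is at $\home$ at time $t$ and $\iota_{e,t}(D_e)$ meets $\iota_{e',0}(D_{e'})$, then $t=0$ and $e=e'$.
\end{enumerate}
\end{defi}

Polynomial vector fields of degree $\le2$, attached to the vertices or edges of a lift, \emph{depend locally on $v$} if their coefficients are fixed finite linear combinations of derivatives of the $v_e$ at real interior points, equivariantly under the shift of rooms. A self-simulation is \emph{$\eta$-correcting} if there are such fields $\alpha_u(v)$ on the lift of $\U'$ for which the operator
\[(Lv)_e=\psi_u^*E_{w_e}(v)+(d\alpha(v))_e\]
satisfies $\|Lv\|_\omega\le\eta\|v\|_\omega$. This operator is the linear part of the \emph{renormalization} $\mathcal R$, which is defined for small $v$ by
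\begin{equation}\label{renorm}
\psi^v_{u'}\circ g_e^{\mathcal Rv}=g^v_{w_e}\circ\psi^v_u\;,\qquad\psi_u^v=\psi_u\circ(\id+\alpha_u(v))\;.
\end{equation}

\subsection{Statement of the main Theorem}\label{statement}

\begin{theo}[Main theorem]\label{main}
Let $M$ be a closed connected manifold of dimension $\ge3$, or a closed connected non-orientable surface. There exist $r_0<\infty$, $\beta>0$, and a $C^\infty$-diffeomorphism $f_0$ isotopic to the identity, such that every $f$ in a neighborhood $\mathcal U$ of $f_0$ in $\Diff^{r_0}(M)$ has the following properties.
\begin{enumerate}[$(1)$]
\item There is a non-empty open set $W$ whose forward iterates are pairwise disjoint and have diameters tending to $0$.
\item For $x\in W$ and every small $\epsilon$, the sequence $\mathsf e_n(x)$ has at least $\exp(\epsilon^{-\beta})$ accumulation points at mutual distances $\ge\epsilon$.
\item $\mathcal E(f,\epsilon)\ge\exp(\epsilon^{-\beta})$ for every small $\epsilon$.
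\end{enumerate}
\end{theo}

Every family with values in $\mathcal U$ has these properties at every parameter. Hence:

\begin{coro}
On these manifolds, and for $r_0\le r\le\infty$, Conjecture \ref{conj} holds in $\Diff^r(M)$ for Baire genericity, for Kolmogorov typicality and for prevalence. No $f\in\mathcal U$ has finitely many physical measures whose basins cover almost all of $M$.
\end{coro}

If $M$ is analytic, then $\mathcal U$ also contains a non-empty open set of analytic diffeomorphisms. We do not estimate $r_0$ or $\beta$, and we do not claim the maximal order $\dim M$. The construction uses reflections of the plane, which is why it does not cover orientable surfaces.

\section{Sketch of proof}\label{sketch}
In section \ref{machine} we define one machine $\U$, whose two coordinates are used as stacks. Pushing a string $I$ on a stack is an affine contraction $p_I$. The machine has two parts. The \emph{interpreter} runs any program written on the stacks. The \emph{driver} is a fixed automaton which leads from a vertex $\vbegin$, without incoming edge, to a vertex $\vend$.

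\begin{prop}\label{selfsim}
For every $\eta>0$, the machine $\U$ has an $\eta$-correcting self-simulation with two more properties.
\begin{enumerate}
\item[$(S_4)$] There are a non-empty set $F$ of edges of $\U$ and $t\ge1$ such that each $w_e$ contains every edge of $F$ at least $2t$ times, and contains at most $t$ occurrences of other edges.
\item[$(S_5)$] There are strings $I,I'$ of symbols of the interpreter, and a path $w_*$ of weight $0$ from $\vend$ to $\home$, such that $g_{w_*}\circ(p_I\times p_{I'})=\psi_{(\vbegin,0)}$. On the closed unit bidisc, its partial maps land in the interiors of the domains.
\end{enumerate}
\end{prop}

\begin{prop}\label{contraction}
Consider an $\eta$-correcting self-simulation with $\eta<1/3$. For $r$ large there is $C$ such that, whenever $\|v\|_r$ is small, $\|\mathcal R^kv\|_r\le C(3\eta)^k\|v\|_r$ for all $k\ge0$.
\end{prop}

Thus a perturbation of $\U$ contains, at each level $k$, a copy of $\U$ with $2^k$ rooms and an exponentially small error. At level $k$ the driver can safely use a memory of size $O(k)$. It visits the rooms, lingers in a subset of its choice, and then enters level $k+1$ by $(S_5)$. Rooms of level $j$ are separated at a scale exponential in $j$, and there are $2^{2^j}$ subsets of them. This gives the next statement, where $\mathcal X$ is a disjoint union of squares $[-20,20]^2$, one for each vertex of $\U$.

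\begin{prop}\label{emergence}
There are $r$, $\beta_0>0$ and an open rectangle $W_0$ at $\vbegin$ with the following property. Let $v$ be independent of the room, with $\|v\|_r$ small. Then the points of $W_0$ have infinite orbits along a common path. These orbits stay at a definite distance from the boundaries of the domains, and the diameters of the images of $W_0$ tend to $0$. For every small $\epsilon$, their empirical measures on $\mathcal X$ have at least $\exp(\epsilon^{-\beta_0})$ accumulation points at mutual distances $\ge\epsilon$.
\end{prop}

Section \ref{embedding} deduces Theorem \ref{main} from this. The core of the paper is Proposition \ref{selfsim}, for which we write a program that imitates $\U'$ and cancels errors. The program is stored in the charts $\psi_u$ and not in $\U$, so it may be much more complicated than $\U$.

\paragraph{Programs.} The \emph{left gates} are the shear $H(x,y)=(x,y+x)$, the following \emph{one-dimensional} gates acting on $x$, and the inverses of all these maps:
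\[T(x)=x+1,\quad S_2(x)=2x,\quad S_3(x)=3x,\quad J(x)=-x,\quad P(x)=\frac x{1+x}\;.\]
The gate $P^{\pm1}$ is \emph{legal} where $\pm\mathrm{Re}\,x>-1$; everything else is legal everywhere. The \emph{left instructions} are the left gates, three \emph{hops} (the identity, with weight $-1$, $0$ or $1$), and four \emph{tests} $\mathrm{split}_\pm$, $\mathrm{join}_\pm$ (the identity, to be used for $x$ near $\pm1$). Gates and tests have weight $0$. Right gates and tests are obtained by exchanging $x$ and $y$.

A \emph{program} is a finite directed graph whose edges carry instructions. A vertex has at most one outgoing edge, or else two which are $\mathrm{split}_+$ and $\mathrm{split}_-$ on the same side. The same holds for incoming edges, with joins. Lifts, $E_w$ and coboundaries are defined as for machines.

Let $\kappa$ be a small power of $1/2$. In a \emph{program with cells} we also allow the gates $Z_\pm(x)=\pm1+\kappa x$ and their inverses, on both sides. Its vertices are partitioned into \emph{cells}, and tests do not change the cell. Two edges represent the same \emph{letter} if they have the same instruction, source cell and target cell.

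Let $\mathfrak g$ be the space of fields $a(x)\partial_x+b(y)\partial_y$ with $a,b$ real polynomials of degree $\le2$. It is invariant under M\"obius maps of each coordinate. A \emph{model error} assigns one vector field to each letter, in each room. This field is
\begin{itemize}
\item in $\mathfrak g$, for hops and affine one-dimensional gates;
\item polynomial of degree $\le2$, for shears;
\item in $\mathfrak g+\{b(x)y\partial_y: b\text{ holomorphic}\}$, for left tests and left $P^{\pm1}$, and symmetrically on the right.
\end{itemize}
The fields need only be defined where they are used.

Model errors can be cancelled exactly, because they repeat. Given $R$, call a point \emph{good} for an instruction if the point and its image lie in the closed bidisc of radius $R$, and if the coordinate $x$ involved satisfies $|x|\le1/2$ for $P^{\pm1}$, and $|x\mp1|\le6\kappa$ for a test of sign $\pm$.

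\begin{prop}\label{words}
For every $R\ge6$ there is $n_0$ with the following property for all small $\kappa$. Any program $\mathsf A$ can be subdivided into a program $\mathsf B$ with cells of at most $n_0$ vertices, each edge $\tau$ becoming a path $\pi_\tau$ of length $\le n_0$ with the same map and weight. At the good points of $\tau$:
\begin{enumerate}[$(a)$]
\item The path $\pi_\tau$ is legal. It contains tests only if $\tau$ is a test, and they have the side and the sign of $\tau$. The part of $\pi_\tau$ preceding such a test has map $Z_\pm\circ\gamma\circ Z_\pm^{-1}$, where $\gamma$ is a legal word from a finite list independent of $\kappa$ and $\mathsf A$.
\item For every model error $m$ we have $E_{\pi_\tau}(m)+(d\alpha)_\tau=0$, where $\alpha_u\in\mathfrak g$ is a fixed linear function of the errors of the gates $J$ and $T$ in the cell of $u$.
\end{enumerate}
\end{prop}

True errors have no reason to repeat, since they may depend on the vertex of the program. The second step hides this vertex from the perturbation. It is stored as a sum of two digits, one deep in each coordinate, and these are never magnified together.

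\begin{prop}\label{hiding}
Let $\mathsf B$ be a program with cells of at most $n_0$ vertices, and let $q_*$ be a vertex without incoming edge. To each letter attach a domain on which it is legal. This domain is a product of two compact convex sets symmetric about $\R$, and for a test the tested coordinate is within $1/3$ of $\pm1$. Then for every $\eta'>0$ there are real affine charts $\psi_q$, and loops $w_\tau$ at $\home$ in $\U$ for the edges $\tau\colon q\to q'$, which satisfy $(S_1)$ and the following properties on these domains.
\begin{enumerate}[$(a)$]
\item The partial maps land in the interiors of the domains of $\U$. Their partial derivatives are at most $\eta'$, except along the tested coordinate of a test, where they are at most $C_0$. At $\home$, the image of $\iota_{\tau,t}$ meets that of $\iota_{\tau',0}$ only if $t=0$ and $\tau,\tau'$ have the same source.
\item If $\|v\|_\omega\le1$, there are a model error $m$ and affine fields $\alpha'_q$ such that
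\[|\psi_q^*E_{w_\tau}(v)+(d\alpha')_\tau-m_\tau-\varrho_\tau|\le\eta'\;.\]
Here $\varrho_\tau=0$ unless $\tau$ is a test. For a left test $\varrho_\tau=\varrho(x)\partial_x$ with $|\varrho(x)|\le C_1|x\mp1|^3$, and symmetrically on the right. The fields $\alpha'_q$, and the $m_\tau$ for $J$ and $T$, depend locally on $v$.
\item $(S_4)$ holds for the $w_\tau$ with $t/\eta'$ in place of $2t$, and $(S_5)$ holds for $\psi_{q_*}$.
\end{enumerate}
The constant $C_0$ depends only on $\U$, and $C_1$ depends only on $\U$ and $n_0$.
\end{prop}

In section \ref{assembly} we express $\U'$ as a program whose tests take place very near $\pm1$. The cubic terms $\varrho_\tau$ are then negligible, and Proposition \ref{selfsim} follows.

\section{Construction of the machine}\label{machine}
\paragraph{Stacks.} Let $\{0,\dots,d_*\}$ be an alphabet containing all the symbols used below, with $0$ as the blank. Let $\sigma>11d_*+5$ be a power of $2$, and put $p_d(x)=(x+11d)/\sigma$. The discs $p_d(\D)$ are disjoint and lie in the open unit disc. For a string $a=a_1\cdots a_m$ put $p_a=p_{a_1}\circ\cdots\circ p_{a_m}$. We regard $p_a(X)$ as a stack with top $a_1$ and \emph{remainder} $X$.

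The edge ``push $d$ on $x$'' is $p_d\times\id$ on $\D^2$, and ``pop $d$ from $x$'' is its inverse; likewise for $y$. A \emph{sweep until $d$} is a loop which pops a symbol from one stack and pushes it on the other, and which exits upon popping $d$. Each of our sweeps is entered by pushing, on the receiving stack, a marker that the loop does not transfer. It therefore complies with the definition of a machine.

\paragraph{The interpreter.} A one-tape Turing machine is \emph{reversible} if each state is left either by a single shift of the head or by rewritings of distinct symbols, and is entered either by a single shift or by rewritings into distinct symbols. The initial state is never entered and the final state is never left. With the two half-tapes as stacks, this is a machine in our sense.

\begin{thm}[Bennett \cite{Ben73}, with the tape reduction of \cite{Ax12}]\label{bennett}
Let $\Phi$ be a length-preserving injection defined on a set of strings, such that $\Phi$ and $\Phi^{-1}$ are computable in polynomial time. Some reversible one-tape Turing machine replaces $z$ by $\Phi(z)$ in polynomial time, on an otherwise blank tape, with the head starting and ending on the first symbol.
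\end{thm}

A \emph{node} of a program is the set of splits with a given source, the set of joins with a given target, or any other single edge. We describe a program by a table, in which a chain of identical gates is one entry with its length in binary. Nodes get binary names of a common length.

A vertex $q$ is coded by a \emph{result symbol}, the table, and the name of the node entering $q$. The result symbol is the incoming instruction, without its sign if it is a join. If no edge enters $q$, we use the symbol ``start'' and a name for $q$. Let $\Phi$ replace the name by that of the node leaving $q$, and the result symbol by a \emph{command symbol}. This is the outgoing instruction, without its sign if it is a split. Theorem \ref{bennett} applies to $\Phi$.

The vertex $\home$ is the initial state of the resulting Turing machine, whose head is on the top of $y$. From its final state we pop the command symbol and branch accordingly. A left command is executed as follows:
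\begin{enumerate}
\item push a marker $\star$ on $y$, and sweep from $x$ to $y$ until a marker $\#$;
\item apply the instruction;
\item push $\#$ on $x$, and sweep from $y$ to $x$ until $\star$;
\item push the result symbol on $y$, arriving at $\home$.
\end{enumerate}
For a right command, exchange $x$ and $y$ in the first three steps. The edge of step 2 has domain $\D^2$, restricted to $|x|\le1/4$ for $P^{\pm1}$ and to $|x\mp1|\le1/2$ for tests. At this step a split branches, and the two joins merge.

\paragraph{The driver.} Fix a list $(j_m,\omega_m)_{m\ge1}$, computable in time polynomial in $m$, with $2^{j_m}\le m$, in which every pair $(j,\omega)$ with $\omega\subset\{0,\dots,2^j-1\}$ appears infinitely often. We first describe an ordinary deterministic automaton with two stacks, whose transitions push, pop or hop. It starts in a state $\vbegin$ which is never entered again. Its input is a self-delimiting string $\mathbf m_k$ on $y$, which codes two strings $I,I'$ of symbols of the interpreter and an integer $k$ in unary.
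\begin{enumerate}
\item If $k=2^m$ with $m\ge1$, it walks through the rooms $s=0,\dots,2^k-1$, keeping $k$ in unary on its stacks. Whenever $\lfloor s/2^{k-j_m}\rfloor\in\omega_m$, it \emph{waits}: it runs a $k$-bit counter through all its values. This takes $O(2^k)$ transitions, and one fixed transition is used at least $2^k$ times. Then it walks back to room $0$.
\item In all cases it halts in a state $\vend$, with $I$ on $x$ and $I'\mathbf m_{k+1}$ on $y$.
\end{enumerate}
Apart from waiting, the number of transitions per room is polynomial in $k$. The stacks hold at most $Ak+A'$ symbols, where $A$ does not depend on $I,I'$.

To turn this automaton into a machine, put a new marker $\bot$ under each stack, and follow each transition by its own \emph{cleaning} routine, which uses a new marker $\diamond$:
\begin{enumerate}
\item push $\diamond$ on $y$, sweep from $x$ to $y$ until $\bot$, and push the name of the transition on $x$;
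\item push $\bot$ on $x$, sweep from $y$ to $x$ until $\bot$, and push a blank on $y$;
\item push $\bot$ on $y$, and sweep from $x$ to $y$ until $\diamond$.
\end{enumerate}
Transitions with the same target state merge at the end of step 1, where they push distinct symbols. Cleaning restores the strings above $\bot$, and it maps both remainders below $\bot$ from $\D$ into the unit disc.

Finally we add an edge from $\vend$ to $\home$ which pushes ``start'' on $y$. This completes $\U$.

\paragraph{Running a program.} A point is \emph{tame} for an instruction if the point and its image lie in the closed bidisc of radius $4$, and if the coordinate $x$ involved satisfies $|x|\le1/8$ for $P^{\pm1}$, and $|x\mp1|\le2/5$ for a test. We will use the following identity, valid for every M\"obius map $\gamma$:
\begin{equation}\label{third}
\big(c\circ\gamma/\gamma'\big)'''=(\gamma')^2\cdot c'''\circ\gamma\;.
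\end{equation}

\begin{lemm}\label{interp}
Let $\mathsf C_\ell$ be obtained from a fixed program by replacing some edges $S_2^{\pm1}$ by chains of $O(\ell)$ copies, and put $n=\lceil\sqrt\ell\,\rceil$. For $\ell$ large, the vertices $q$ have distinct codes $z_q$ of length $n$, with charts $\phi_q=p_{0^n\#}\times p_{z_q\#}$, and each edge $\tau\colon q\to q'$ has a loop $w$ at $\home$ of the same weight with $g_w\circ\phi_q=\phi_{q'}\circ g_\tau$. None of these codes occurs at $\home$ in the middle of $w$. At the tame points of $\tau$, and for $\|v\|_\omega\le1$:
\begin{enumerate}[$(a)$]
\item the partial maps land in the interiors of the domains, and have derivative at most $C_0$;
\item the field $V=\phi_q^*E_w(v)$ and its derivatives of order $\le6$ are bounded by $K=e^{O(\sqrt\ell)}$;
\item $|\partial_x^3V^x|+|\partial_x\partial_yV^y|\le C_0$ if $\tau$ is a left instruction other than a shear, and symmetrically on the right.
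\end{enumerate}
The constant $C_0$ depends only on $\U$.
\end{lemm}
\begin{proof}
The codes have length $O(\log\ell)$, and we pad them with blanks. The Turing machine takes $(\log\ell)^{O(1)}=o(n)$ steps, so it never reaches $\#$. When a left instruction is applied, $x$ equals its remainder $X$, while $Y$ lies under $2n+1$ symbols. So the instruction acts on $(X,Y)$ as itself, except that $H$ acts as $(X,Y+\sigma^{2n+1}X)$. We compensate for this in the table, by dividing $X$ by $\sigma^{2n+1}$ before each left shear and multiplying it back afterwards. The right side is symmetric. The added vertices have their own codes.

On a fixed neighborhood of the tame points, the partial maps have bounded derivative, and they stay at a distance from the boundaries of the domains which is bounded below in terms of $\U$. This gives $(a)$, and Cauchy's estimates bound the derivatives of $v$ there. There are $O(n^2)$ partial maps, and their inverses have derivative $\sigma^{O(n)}$. This gives $(b)$.

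In case $(c)$, each partial map is the product of a M\"obius map $\gamma$ of $x$ and an affine map of $y$. By \eqref{third}, it contributes at most $C(|\gamma'|^2+|\gamma'|)$. We have $|\gamma'|\le C\sigma^{-i}$, where $i$ is the height of the stack $x$. The sweeps meet each height a bounded number of times, and the Turing machine makes $o(n)$ steps at heights $\ge n/2$. So the sum is bounded.
\end{proof}

\section{Cancellation of model errors (Proof of Prop. \ref{words})}
We first work with words in the letters of one cell, written as compositions. For a model error $m$, the error of a word obeys $E(w'w)=E(w)+w^*E(w')$. A word is \emph{closed} if its map is the identity. It is \emph{null} if moreover its error vanishes for every $m$. All model errors take values in the space
\[\mathfrak M=\{a\,\partial_x+b\,\partial_y:\ \partial_x^3a=0,\ \partial_y^3b=0\}\;,\]
which is invariant under M\"obius maps of each coordinate.

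\subsection{Frames}
Put $\Lambda=\Z[1/6]$. A \emph{frame} on a compact set $K\subset\C$ is a M\"obius map given by a word in the one-dimensional gates which is legal on $K$. Let $\rho(\gamma)\in M_3(\Lambda)$ be the matrix of $\gamma^*$ in the basis $(x^i\partial_x)_{0\le i\le2}$, and let $e_{ij}$ be the matrix units.

\begin{lemm}\label{frames}
Let $K\subset\C$ be compact.
\begin{enumerate}[$(a)$]
\item Every element of $M_3(\Lambda)$ is a finite sum $\sum n_\gamma\rho(\gamma)$ over frames on $K$, with $n_\gamma\in\Z$ and $\sum n_\gamma=0$.
\item There is a finite set $\mathcal F$ of frames sending $K$ into $\{|x|<1/2\}$, such that every finite set of frames containing $\mathcal F$ carries positive integers $n_\gamma$ with $\sum n_\gamma\rho(\gamma)=0$.
\end{enumerate}
\end{lemm}
\begin{proof}
$(a)$ The matrices which, for every $K$, are integer combinations of the $\rho(\gamma)$ form a ring. For the multiplication by $s=\pm2^i3^j$ we have $\rho(s)=\mathrm{diag}(s^{-1},1,s)$, so
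\begin{equation}\label{idem}
e_{00}=\rho(3)(2-\rho(2))(1-\rho(-1)),\qquad e_{22}=\rho(\tfrac13)(2-\rho(\tfrac12))(1-\rho(-1))\;.
\end{equation}
Hence the ring contains $\Lambda e_{00}$, $\Lambda e_{22}$ and $e_{11}$. It contains $\rho(T)$. It also contains $\rho(P)$. Indeed $P_t(x)=P(tx)/t$ is a frame on $K$ for $t=2^{-j}$ small, and $\rho(P_t)$ is quadratic in $t$, so $\rho(P_1)$ is an integer combination of $1$, $\rho(P_t)$ and $\rho(P_{2t})$. Each off-diagonal entry equals $1$ or $2$ in $\rho(T)$ or in $\rho(P)$. So the ring is $M_3(\Lambda)$. The combinations with $\sum n_\gamma=0$ form a two-sided ideal. It contains $e_{00}$ by \eqref{idem}, so it is the whole ring.

$(b)$ Take finitely many frames $\gamma$ whose matrices span $M_3(\mathbb Q)$. After a common translation, they send $K$ into $\{\mathrm{Re}\,x>0\}$. There $1/x=1-P(x-1)$ is legal, so the maps $\pm\gamma$ and $\pm1/\gamma$ are frames. The matrices of the four maps $\pm x$, $\pm1/x$ sum to zero. Let $\mathcal F$ consist of these frames, followed by a common strong contraction. Its matrices span, and they satisfy a relation with positive coefficients. The opposite of any further sum of matrices is a rational combination of them. Add a large multiple of the positive relation and clear denominators.
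\end{proof}

\subsection{Exact inverses}
\begin{lemm}\label{null}
Let $\Theta$ be a one-dimensional gate, or a closed word legal everywhere whose error lies in $\mathfrak M$. On any compact set where $\Theta$ is legal, some legal null word starts with $\Theta$.
\end{lemm}
\begin{proof}
We may assume that the set is a product $K\times K'$. Let $\Theta$ be a gate, say a left one. Consider the graph whose vertices are the frames on $K$, with an edge $(g,\gamma)$ from $\gamma$ to $g\gamma$ whenever the gate $g$ is legal on $\gamma(K)$. Choose a finite connected subgraph containing $(\Theta,\id)$ and all the $(g,\gamma)$ with $\gamma\in\mathcal F$. By Lemma \ref{frames}$(b)$, its edges have positive multiplicities $n(g,\gamma)$ with $\sum_\gamma n(g,\gamma)\rho(\gamma)=0$ for each $g$. This remains true after adding the reversed edges $(g^{-1},g\gamma)$ with the same multiplicities, which makes the graph balanced. The degrees $q(\gamma)=\sum_gn(g,\gamma)$ satisfy $\sum q(\gamma)\rho(\gamma)=0$. Define $n'$ and $q'$ in the same way for $K'$.

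At a pair $(\gamma,\gamma')$, give the left gate $g$ the multiplicity $n(g,\gamma)q'(\gamma')$, and the right gate $g$ the multiplicity $q(\gamma)n'(g,\gamma')$. This graph is connected and balanced. So it has an Eulerian circuit starting with $\Theta$ at $(\id,\id)$. The left letter $g$ contributes to its error the sum
\[\sum_{\gamma,\gamma'}n(g,\gamma)\,q'(\gamma')\,(\gamma\times\gamma')^*m_g\;.\]
As $m_g\in\mathfrak M$, the first component vanishes upon summing over $\gamma$, and the second upon summing over $\gamma'$. Right letters are symmetric. So the circuit is null.

The rest of the circuit is an \emph{exact inverse} of $\Theta$: it undoes both its map and its error. From now on inverses are taken in this sense, on whichever compact set is needed. In particular, for a closed word $w$,
\begin{equation}\label{conjug}
E(\gamma^{-1}w\gamma)=\gamma^*E(w),\qquad E(w^{-1})=-E(w)\;.
\end{equation}

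Now let $\Theta$ be closed. Take positive relations $(n_\gamma)$ on $K$ and $(n'_{\gamma'})$ on $K'$ which involve the identity. Concatenate the conjugates of $\Theta$ by $\gamma\times\gamma'$, each $n_\gamma n'_{\gamma'}$ times, starting with $\Theta$ itself. The same computation shows that the result is null.
\end{proof}

Apply the second case to a shear followed by the opposite shear, and to a hop into another cell followed by the opposite hop back. This gives exact inverses for shears and hops too.

\subsection{Perfect gates}
\begin{lemm}\label{perfect}
There is $\alpha\in\mathfrak g$, linear in the errors of $J$ and $T$, with the following property. For each gate $T,S_2,S_3,J,P,H$ of either side, and each compact set on which it is legal, some legal word independent of $m$ has the same map and has error zero for $m+d\alpha$.
\end{lemm}
We call such a word \emph{perfect}. Its exact inverse is perfect too.
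\begin{proof}
A linear form $\varphi(m)$ is \emph{$x$-removable} if, for all $\lambda\in\Lambda$ and $0\le i\le2$, and on every compact set, $\lambda\varphi(m)x^i\partial_x$ is the error of a legal closed word. These forms are a $\Lambda$-module. We define $y$-removable forms symmetrically. An error whose coefficients are removable is cancelled by inserting closed words.

\emph{Claim. If a closed word is legal near the origin and its error lies in $\mathfrak g$, then the coefficients $c_0,c_1,c_2$ of its first component are $x$-removable.}

Indeed, given a compact set, express $\lambda e_{ij}$ by Lemma \ref{frames}$(a)$, with frames acting on $x$. Since $\sum n_\gamma=0$, this combination kills the second component. Conjugate the word by a homothety $s=2^{-k}$ or $3^{-k}$, so small that the result is legal on the images of these frames. By \eqref{conjug}, $s^{j-1}\lambda c_jx^i\partial_x$ is the error of a legal closed word. The two values of $s^{j-1}$ generate an additive group containing $1$, which proves the claim.

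\emph{Affine one-dimensional gates.} Let $c_g(x)\partial_x$ be the first component of the error of $g$. We compute modulo $x$-removable forms, using the claim for each relation. Consider first the left gates. The relation $J^2=\id$ shows that $c_J$ has no linear term. A coboundary of an even field then makes $c_J=0$. As $S_p$ commutes with $J$, we get $c_{S_p}=\chi_px$ for $p=2,3$. Write $c_T=c_0+c_1x+c_2x^2$. The relation $S_2T=T^2S_2$ reads
\[c_T(x)+\chi_2(x+1)=\chi_2x+\tfrac12\big(c_T(2x)+c_T(2x+1)\big)\;.\]
It gives $3c_2=0$, then $c_1=0$, then $\chi_2=0$. The relation $S_3T=T^3S_3$ now gives $\chi_3=0$. The coboundary of $c_0x\partial_x$ removes $c_0$ and does not affect $J,S_2,S_3$. If $g$ is a right affine gate, it commutes with the left $J$ and $T$. So $c_g$ is invariant under $J^*$ and $T^*$, hence zero. The second components are symmetric. This defines $\alpha$ and makes the affine gates perfect. From now on we use $m+d\alpha$ and these perfect words.

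\emph{The gate $P$.} The error of the left $P$ is $c(x)\partial_x+\xi$, with $c$ quadratic and $\xi=\sum_{i\le2}b_i(x)y^i\partial_y$. Its commutators with the right gates $J$ and $T$ have errors $(1-\rho(J))\xi$ and $(1-\rho(T))\xi$, where the matrices act in the variable $y$. These two matrices generate $M_3(\Lambda)$ as a left ideal. By \eqref{conjug} and Lemma \ref{frames}$(a)$, applied in $y$, we can cancel $\xi$. There remains $c=c_0+c_1x+c_2x^2$. The relations
\[2P(P(x))=P(2x),\qquad 2P(x+1)-1=P(x/2)\]
are legal near $0$. Modulo removable forms they give
\[c(x)+c_0(1+x)^2+c_1x(1+x)+c_2x^2=\tfrac12c(2x),\qquad c(x+1)=2c(x/2)\;.\]
The first implies $c_0=c_1=0$, and then the second implies $c_2=0$.

\emph{The shear.} Its error has degree $\le2$. Its commutator with $-\id$ has as error the image of this field under $1-(-\id)^*$. A homothety $s$ acts on the homogeneous parts of degrees $0,1,2$ as $\mathrm{diag}(s^{-1},1,s)$. By \eqref{idem} we can cancel the parts of degrees $0$ and $2$, which leaves a linear field $z\mapsto Bz$. Let $\theta$ be the translation by a basis vector $\mathbf e$. Then $H\theta=\theta'H$ for an integer translation $\theta'$, and this relation has the constant error $B\mathbf e$. So the first row of $B$ is $x$-removable and the second is $y$-removable. This cancels the diagonal terms. The term $B_{21}x\partial_y$ is cancelled by \eqref{conjug}, since $x\partial_y=H^*(y\partial_y)-y\partial_y$. The term $B_{12}y\partial_x$ is cancelled in the same way with the right shear.
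\end{proof}

\begin{proof}[Proof of Proposition \ref{words}]
We create one cell for each vertex $u$ of $\mathsf A$, and take $\alpha_u$ from Lemma \ref{perfect}.

We first make the hops between two cells perfect. Lemma \ref{frames}$(a)$, applied to the identity matrix, gives frames $\gamma_0,\dots,\gamma_{2k}$ with $\sum(-1)^i\rho(\gamma_i)=0$. Let $\Gamma_i$ be a perfect word for $\gamma_i\times\gamma_i$ in the first cell, followed by the hop, followed by a perfect word for $(\gamma_i\times\gamma_i)^{-1}$ in the second cell. The error of the hop lies in $\mathfrak g$. Hence $\Gamma_{2k}\Gamma_{2k-1}^{-1}\cdots\Gamma_1^{-1}\Gamma_0$ has error zero, and it has the map and the weight of the hop.

For a test of sign $\pm$, let $\Theta$ execute $Z_\pm$, $\mathrm{split}_\pm$, $\mathrm{join}_\pm$, $Z_\pm^{-1}$ in this order. Complete $\Theta$ into a null word on the bidisc of radius $R$, by Lemma \ref{null}. The frames used do not depend on $\kappa$. A cyclic rotation of a null word is null, so we may make it start with the split, or end with the join.

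Now replace an edge $u\to u'$ of $\mathsf A$ as follows. A hop becomes a perfect hop from the cell of $u$ to that of $u'$. A gate becomes its perfect word followed by a perfect hop of weight $0$. A split becomes the null word starting with it, followed by such a hop. A join becomes such a hop, followed by the null word ending with it. The result is a program. All the words come from a finite list which depends only on $R$, and each vertex of $\mathsf A$ meets at most four edges. This gives $n_0$ and $(a)$. Each path has error zero for $m+d\alpha$, which is $(b)$.
\end{proof}

\section{Hiding the vertex (Proof of Prop. \ref{hiding})}
\subsection{Digits, moves and bundles}
We may assume $n_0\ge2$. For $p=3,5$ put $G_p=\mathbb F_p^{n_0}$, and identify the vertices of each cell with distinct basis vectors. Let $G$ be $G_3$, $G_5$ or $G_3\times G_5$. Choose $\chi\colon G\to\{\pm1,2,\frac12\}$ with $\sum\chi=\sum1/\chi=0$. This is possible as $|G|$ is odd and at least $9$: take $2$ and $\frac12$ twice each, $-1$ five times, and pairs $\pm1$.

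A \emph{digit of type $G$} is an element $a\in G^8$. It has
\begin{itemize}
\item a \emph{value} $[a]=a_1+a_2+a_3+a_4$;
\item a \emph{twist} $\chi(a)=\chi(a_5)\chi(a_6)\chi(a_7)\chi(a_8)$;
\item a \emph{position} $\hat a=\pm1\pm4^{-1}\pm4^{-2}\cdots$, where the finite sequence of signs is the concatenation of binary codes of $a_1,\dots,a_8$ of a fixed length.
\end{itemize}
A \emph{class} is the set of digits with a given type and value. For $j\le3$, the function $\hat b^j$ is a sum of functions of at most three coordinates of $b$. Hence, for every class $B$,
\begin{equation}\label{prouhet}
\sum_{b\in B}\hat b^j\ \text{ depends only on the type},\qquad\sum_{b\in B}\chi(b)^{\pm1}\,\hat b^j=0\qquad(0\le j\le3)\;.
\end{equation}

A \emph{configuration} is a triple $(\mathsf s,a,b)$, where $a$ and $b$ are the left and right digits, and $\mathsf s$ is a \emph{state} which determines their types. A \emph{left move} is a partial injection $(\mathsf s,a)\mapsto(\mathsf s',a')$ which ignores $b$. It may also apply one left instruction to the data. A split then records its sign in the state, and a join erases its sign from the state. Right moves are symmetric. Each stage of the construction uses new states.

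A family $(\Omega_q)_q$ of sets of configurations is \emph{blind} if, for each $(\mathsf s,a)$, the sets $\{b:(\mathsf s,a,b)\in\Omega_q\}$ are all empty or all classes, and if the same holds with the sides exchanged. The basic example is the \emph{bundle} of type $G=G_p$, with an index set $\mathcal I$ of at least two elements:
\[\Omega_q=\{((i,z),a,b):\ i\in\mathcal I,\ z\in G,\ z+[a]+[b]=q\}\;.\]
For each $q$, its elements are parametrized by the \emph{strands} $(i,z,a,\pi)$, where $\pi=(b_2,\dots,b_8)$. There are $|\mathcal I|\,|G|^{16}$ strands. A sequence of moves is \emph{blind} if all the families it goes through are blind.

\begin{lemm}\label{switch}
Every permutation of the strands of a bundle is realized, for all $q$ at once, by a blind sequence of moves.
\end{lemm}
\begin{proof}
Write $\xi=(i,z)$. A right move can apply any permutation to $(\xi,\pi)$, adjusting $b_1$ so as to preserve $z+[b]$. A left move can apply to $(\xi,a)$ any permutation which preserves $z+[a]$. These moves send the bundle onto a copy of itself, so they are blind.

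After conjugating by permutations of $\xi$, we can exchange $(\xi,a)$ with $(\xi',a')$, for all $\pi$ at once, whenever $\xi\ne\xi'$. Take a third $\xi''$, and exchange $(\xi',\pi)$ with $(\xi'',\pi')$ for all left digits at once. The supports of these two involutions meet in one strand. So their commutator is a $3$-cycle on $(\xi,a,\pi)$, $(\xi',a',\pi)$, $(\xi'',a',\pi')$. Such triples connect all the strands, hence these cycles generate the alternating group. The first involution is odd, since $|G|^7$ is odd.
\end{proof}

\begin{lemm}[Bridge]\label{bridge}
There are two bundles, of types $G_3$ and $G_5$, and a blind sequence of moves which permutes the union of their strands, independently of $q$, and sends some strands from each bundle to the other.
\end{lemm}
\begin{proof}
Take the index sets $G_5^7$ and $G_3^7$ respectively. Let $\theta\colon G_3\to G_5$ be any map which matches the basis vectors. In the first bundle, a right move replaces $(i,b)$ by the digit of type $G_3\times G_5$ with value $([b],\theta[b])$ and last seven coordinates $(\pi,i)$. Treat the second bundle symmetrically. The families obtained are blind. In both, when $(z,a)=(0,0)$, the right digit runs over the class of value $(q,q)$. A left move exchanges these two sets of configurations and fixes the others. Then undo the right moves.
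\end{proof}

\subsection{Following an edge}
By B\'ezout's identity there are a \emph{forward} bundle of type $G_3$, with strands $f_0,\dots,f_N$, and a \emph{backward} bundle of type $G_5$, with strands $b_1,\dots,b_N$. The integer $N$ depends only on $n_0$. To follow an edge of $\mathsf B$, we will cross it $N+1$ times forward and $N$ times backward.

\paragraph{Crossings.} The \emph{out-label} of a vertex is the letter of its outgoing edges, without the sign for a split. The \emph{in-label} is defined likewise, with joins. We use a special label when there is no edge.

A label can be \emph{revealed} as follows. Let $\phi$ be a linear map which sends each vertex of the cell to a basis vector representing its label. A left move appends $\phi(z+[a])$ to the state, and a right move adds $\phi([b])$ to this register, which then contains $\phi(q)$. This is blind when $q$ runs over the vertices with a given label. The inverse moves \emph{erase} the label.

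The forward bundle crosses an edge in five steps:
\begin{enumerate}
\item reveal the out-label;
\item apply the instruction, unless it is a join;
\item now that the letter is known, apply to $z$ and $a$, and then to $b$, a permutation of the basis of $G$ which sends the source of each edge with this letter to its target, and undo its effect on the strands by Lemma \ref{switch};
\item apply the instruction if it is a join;
\item erase the in-label.
\end{enumerate}
This sends each strand of $\Omega_q$ to the same strand of $\Omega_{q'}$. It is blind when $q\to q'$ runs over the edges with a given letter. The backward bundle undergoes the inverse steps, in type $G_5$.

\paragraph{Stations.} Each cell has a station. It consists of two \emph{switches}, of types $G_3$ and $G_5$, and of enough bridges to carry more than $N$ strands in each direction. The first switch receives the forward bundle from the incoming edge and the $G_3$-bundles from the bridges. It permutes all their strands by Lemma \ref{switch}, and feeds the forward bundle of the outgoing edge and the bridges. The second switch does the same with the backward bundles and the $G_5$-bundles.

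We choose the two permutations so as to obtain the following routes, in which a prime refers to the outgoing edge.
\begin{itemize}
\item For $1\le i\le N$, the strand $f_{i-1}$ takes one bridge strand to the second switch and leaves as $b_i$.
\item For $1\le i\le N$, the strand $b'_i$ takes one bridge strand to the first switch and leaves as $f'_i$.
\item The remaining bridge strands form a connected balanced graph on the two switches. The strand $f_N$ follows an Eulerian circuit of this graph and leaves as $f'_0$.
\end{itemize}
The station is blind when $q$ runs over the cell. For each $q$, these routes use every strand of the station exactly once.

Let $\mathbf c_q$ be the configuration in which $f'_0$ leaves the station. The itinerary of an edge $\tau\colon q\to q'$ starts at $\mathbf c_q$, crosses by the strands $f_0,b_1,f_1,\dots,b_N,f_N$, and ends at $\mathbf c_{q'}$. The data return to the same value after each round trip, so the tests always select the same edge. A configuration of a bundle determines its vertex and its strand. Hence no $\mathbf c_{q''}$ is met in the middle of the itinerary.

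\subsection{From moves to instructions}
Let $h$ be large, and then $\ell$ large. Put $\mu=6^{-h}$, $\delta=2^{-\ell}$ and $\lambda=\delta^3$. We build a program $\mathsf C_\ell$ having the states among its vertices. The data $(X,Y)$ in the configuration $(\mathsf s,a,b)$ are represented, at the vertex $\mathsf s$, by
\begin{equation}\label{chart}
x=\delta\hat a+\lambda\chi(a)X,\qquad y=\delta\hat b+\lambda\chi(b)Y\;.
\end{equation}

A left move first \emph{opens} $a$. It multiplies $x$ by $2^\ell$. For each sign of $\hat a$ it performs a split, subtracts the sign and multiplies by $4$. It then rescales to $x=\lambda X$. This is a tree, whose leaves remember $(\mathsf s,a)$. Next comes the instruction, if there is one. Finally the move \emph{closes} $a'$, by the inverse of the opening of $(\mathsf s',a')$. The instructions on $X$ are implemented as follows.
\begin{itemize}
\item A hop is applied directly. For a test, multiply $x$ by $1/\lambda$, test, and multiply by $\lambda$.
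\item For a one-dimensional gate, multiply $x$ by $3^{-h}$ and then by $2^{3\ell-h}$, so that $x=\mu X$, and undo this at the end. The linear gates are applied directly, and $P^{\pm1}$ is applied $6^h$ times. The gates $Z_\pm$ are words in $S_2^{-1}$ and $T^{\pm1}$.

For $T$, take integers $0\le m_p<p^h$ with $m_22^{-h}-m_33^{-h}=\mu$. Let $\theta_p$ be the word which multiplies by $p^h$ and then, for each of the $h$ base-$p$ digits of $m_p$, starting from the lowest, adds it and divides by $p$. It translates by $m_pp^{-h}$. We use $\theta_3^{-1}\theta_2$.
\item For a shear, a right move first stores $y$ without twist, as $\delta\hat b+\lambda Y$. The left move then applies $H^{\pm1}$ when $x=\lambda X$. A last right move restores the twist.
\end{itemize}
Right moves are symmetric. All the points reached are tame, and Lemma \ref{interp} applies to $\mathsf C_\ell$. This defines the loops $w_\tau$. The chart $\psi_q$ is \eqref{chart} for $\mathbf c_q$, followed by $\phi_{\mathsf s}$. Property $(S_1)$ holds by construction.

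At each step of a left move without shear, the point is
\[\iota_b(X,Y)=\big(\gamma(X),\ \delta\hat b+\lambda\chi(b)Y\big)\;,\]
where $\gamma$ is a M\"obius map independent of $b$, and $|\gamma'|\ge c(h)\lambda$. Summing geometric series over the steps of the move, we find
\begin{equation}\label{sums}
\begin{array}{ll}
\sum|\gamma'|=O(\delta^2)&\text{for a hop or no instruction},\\[2pt]
\sum|\gamma'|=O(2^{-h})&\text{for an affine one-dimensional gate},\\[2pt]
\sum|\gamma'|^2=O(6^{-h})&\text{for }P^{\pm1},\\[2pt]
\sum|\gamma'|^2\le4,\quad|\gamma'|\le1&\text{for a test},
\end{array}
\end{equation}
with constants independent of $h$ and $\ell$.

Together with Lemma \ref{interp}$(a)$, this gives the bounds in $(a)$; for a shear, the maps from the data to the point have derivative $O(\delta^2)$. The last assertion of $(a)$ holds because distinct vertices have distinct codes, and distinct digits give disjoint images in \eqref{chart}.

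\subsection{The errors}
Let $\|v\|_\omega\le1$. Fix a step of a left move without shear, with its field $V$ from Lemma \ref{interp}, and let $B$ be a class. Expand $V$ to order $3$ in $y$ at $y=0$. As $\lambda=\delta^3$,
\[V(x,\delta\hat b+\lambda\chi(b)Y)=\sum_{j\le3}\frac{\delta^j\hat b^j}{j!}\partial_y^jV(x,0)+\lambda\chi(b)Y\,\partial_yV(x,0)+O(K\delta^4)\;.\]
The pull-back divides the first component by $\gamma'$ and the second by $\lambda\chi(b)$. By \eqref{prouhet},
\begin{equation}\label{classsum}
\sum_{b\in B}\iota_b^*V=\frac{c(\gamma(X))}{\gamma'(X)}\,\partial_X+|B|\,\partial_yV^y(\gamma(X),0)\,Y\partial_Y+O(K\delta)\;,
\end{equation}
where
\[c(x)=\sum_{j\le3}\frac{\delta^j}{j!}\Big(\sum_{b\in B}\hat b^j\Big)\partial_y^jV^x(x,0)\;.\]
The main term of \eqref{classsum} depends on $B$ only through its type. There are $O(\ell)$ steps in all, and $\ell K\delta\to0$.

Now sum over the steps of the move and over a member $\Omega_q$ of a blind family. Up to $o(1)$ as $\ell\to\infty$, we obtain a field $A(X)\partial_X+A_1(X)Y\partial_Y$ which \emph{does not depend on $q$}. By \eqref{third} and Lemma \ref{interp}$(c)$,
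\begin{equation}\label{AB}
|A'''|\le2C_0|\Omega_q|\sum|\gamma'|^2,\qquad|A_1'|\le C_0|\Omega_q|\sum|\gamma'|\;.
\end{equation}
Replace $A$ by its Taylor polynomial of degree $2$ at a real point, which we take to be $\pm1$ for a test. Except for $P^{\pm1}$ and tests, replace $A_1$ by its value there. The field now has the form required of a model error. By \eqref{sums} and \eqref{AB} it has changed by $O(2^{-h})+o(1)$, except for a test, where the change is $\varrho(X)\partial_X$ with $|\varrho(X)|\le2C_0|\Omega_q|\,|X\mp1|^3$. Only the $2N+1$ crossing strands perform the test. This gives $C_1$, which depends only on $\U$ and $n_0$.

In the left move of a shear, the maps $\iota_b$ are affine, with $\|D\iota_b\|=O(\delta^2)$ and $\|D\iota_b^{-1}\|=O(\delta^{-3})$. So the second derivatives of $\iota_b^*V$ are $O(K\delta)$. Moreover $\iota_b$ depends on $b$ only through the translation of $y$ by $\delta\hat b$. By the same expansion and the first part of \eqref{prouhet}, the sum over a class is an affine field independent of the class, up to $O(K\delta)$.

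For a vertex $q$, let $S_q$ be the total error of its station, and let $S'_q$ be the part due to the routes $b_i'\to f_i'$. Both are expressed in the data at $q$. The error of an edge $\tau\colon q\to q'$ is
\[\psi_q^*E_{w_\tau}(v)=\big(\text{error of the $2N+1$ crossings}+g_\tau^*S_{q'}\big)+\big(S'_q-g_\tau^*S'_{q'}\big)\;.\]
The first bracket is a sum over blind families. By the above it equals $m_\tau+\varrho_\tau+O(2^{-h})+o(1)$, where $m_\tau$ depends only on the letter and the room. It is a model error, because one-dimensional gates preserve $\mathfrak g$ and shears preserve the degree. The second bracket is a coboundary. Each term of $S'_q$ has second derivatives $O(K\delta)$, as in the case of the shear. So we may take for $-\alpha'_q$ the affine part of $S'_q$ at the origin. All the Taylor coefficients used depend locally on $v$. This proves $(b)$, for $h$ large and then $\ell$ large.

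\medskip
It remains to prove $(c)$. Let $F$ be the set of edges of $\U$ which pop or push a blank in the sweeps of the four commands $S_2^{\pm1}$. Each $w_\tau$ contains a left and a right move, so it executes each of these commands at least $\ell$ times. It therefore contains each edge of $F$ at least $\ell n/2$ times. It executes $O(\ell)$ such commands and $O(1)$ others. So the other edges occur $\ell(\log\ell)^{O(1)}=o(\ell n)$ times.

Finally, consider the forward bundle of the cell of $q_*$, with the in-label of $q_*$ revealed. No move leads to its states. Add to $\mathsf C_\ell$ a new vertex without incoming edge, and a chain of gates from it which sends $(X,Y)$ to the point \eqref{chart} for the strand $f_N$ of $\Omega_{q_*}$ in this bundle. These gates multiply by $\lambda$ and close both digits, with the joins omitted. They are tame on the unit bidisc. The moves then erase the label and follow the Eulerian circuit to $\mathbf c_{q_*}$. The code of the new vertex begins with ``start'', which is the symbol pushed by the edge leaving $\vend$. This gives $(S_5)$, and ends the proof of Proposition \ref{hiding}.\qed

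\section{The self-simulation (Proof of Prop. \ref{selfsim})}\label{assembly}
\paragraph{Sharp tests.} Consider finitely many disjoint closed discs in $\D$ with real centers, each marked $+1$ or $-1$. By Runge's theorem, some real polynomial $Q$ with $Q(0)=\pm1$ is as close as we wish to the marks near these discs. Since $P(tx)=tx-t^2x^2+\cdots$, the closed real span of the functions $P(2^{-j}x)$, $j\ge4$, on $\{|x|\le6\}$ contains successively $x,x^2,\dots$ So there is a finite sum
\[\varphi(x)=Q(0)+2^{-m}\sum_{j\ge4}n_jP(2^{-j}x),\qquad n_j\in\Z,\]
such that $|\varphi\mp1|\le\kappa$ and $|\varphi'|\le\kappa$ on the discs marked $\pm1$.

The map $\Psi(x,y)=(x,\kappa y+\varphi(x))$ is a word in the gates. Indeed, multiply $y$ by $\kappa2^{-m'}$. For each $j$, send $x$ to $2^{-m-m'}P(2^{-j}x)$, apply $H^{n_j}$, and send $x$ back. Then multiply $y$ by $2^{m'}$ and add $Q(0)$. Suppose that $x$ lies in one of the discs and $y\in\D$. For $m'$ large, all the points reached lie in $\D^2$, and $P^{\pm1}$ is applied only where $|x|\le1/2$.

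Thus $\Psi$, followed by a right split and by $\Psi^{-1}$ in each branch, finds the mark of the disc containing $x$. The tested coordinate is within $6\kappa$ of $\pm1$. Moreover the derivative of
\begin{equation}\label{bounded}
Z_\pm^{-1}\circ\Psi(x,y)=\big(x,\ y+(\varphi(x)\mp1)/\kappa\big)
\end{equation}
and its inverse have norm at most $2$. The same construction applies with the sides exchanged.

\paragraph{The program.} We turn $\U'$ into a program $\mathsf A$. At each vertex, a tree of sharp tests selects the outgoing edge $e$. A word in the gates then applies $g_e$, and a hop adds its weight. The inverse of a tree of sharp tests merges the incoming edges. Starting from $D_e$, all the points reached are good, for a radius $R$ which depends only on $\U$. The number of tests on the path of $e$ is bounded in terms of $\U$.

Apply Proposition \ref{words} to $\mathsf A$. The resulting $n_0$ \emph{does not depend on $\kappa$}. To each letter of $\mathsf B$, attach the product of the convex hulls of the two projections of the set of points at which it is used. For a test, the tested coordinate is within $O(\kappa)$ of $\pm1$. So, for $\kappa$ small, Proposition \ref{hiding} applies with $q_*=(\vbegin,0)$. For an edge $e$ of $\U'$, let $w_e$ be the concatenation of the loops $w_\tau$ along its path in $\mathsf B$.

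\paragraph{Verification.} Properties $(S_1)$, $(S_3)$ and $(S_5)$ follow at once, and $(S_4)$ holds for $\eta'$ small. Below, $C$ denotes constants independent of $\kappa$ and $\eta'$.

By \eqref{bounded} and Proposition \ref{words}$(a)$, the map from $D_e$ to the data at a test has the form $Z_\pm\circ\Xi$, where $\Xi$, $D\Xi$ and $(D\Xi)^{-1}$ are bounded by $C$. Hence $\|D\iota_{e,t}\|\le C\kappa+C(\kappa)\eta'$ for all $t$. Also the pull-back of $\varrho_\tau$ by $Z_\pm\circ\Xi$ is at most $C\kappa^3/\kappa$.

Sum the estimates of Proposition \ref{hiding}$(b)$ along the path of $e$. The coboundaries telescope, and the model errors add up to $-(d\alpha)_e$ by Proposition \ref{words}$(b)$. So on $D_e$,
\[|\psi_u^*E_{w_e}(v)+(d(\alpha+\alpha'))_e|\le\big(C\kappa^2+C(\kappa)\eta'\big)\|v\|_\omega\;.\]
The fields $\alpha+\alpha'$ depend locally on $v$. Choose $\kappa$ small, and then $\eta'$ small. Then $(S_2)$ holds and the self-simulation is $\eta$-correcting.\qed

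\section{Contraction of the renormalization (Proof of Prop. \ref{contraction})}
Take $r$ so large that $\alpha(v)$ involves only derivatives of order $\le r-2$. By \eqref{renorm}, $(\mathcal Rv)_e(z)$ is a fixed smooth function of $z$, of the coefficients of $\alpha(v)$, and of the vectors $v(\iota^v_{e,t}(z))$, where the $\iota^v_{e,t}$ are the perturbed partial maps. This function vanishes when these coefficients and vectors do. We have $\|\iota^v_{e,t}-\iota_{e,t}\|_r\le C_r\|v\|_r$. So, for $\|v\|_r$ small,
\begin{equation}\label{quad}
\|\mathcal Rv-Lv\|_{r-1}\le C_r\|v\|_r^2\;.
\end{equation}
In $D^r(\mathcal Rv)$, the top derivative of $v$ appears only through the terms $D^rv\cdot(D\iota^v_{e,t})^{\otimes r}$. By $(S_2)$,
\begin{equation}\label{top}
\|D^r(\mathcal Rv)\|_\infty\le C(2/3)^r\|D^rv\|_\infty+C_r\|v\|_{r-1}\;,
\end{equation}
with $C$ independent of $r$. The same bound holds for $L$. Thus, for $r$ large,
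\[\|Lv\|_r\le\tfrac\eta4\|v\|_r+C_r\|v\|_{r-1}\;.\]

On a rectangle, the unit ball of $C^r$ is totally bounded in $C^{r-1}$, and polynomials are dense in it. Hence any error with $\|v\|_r\le1$ can be written $v'+v''$, where the components of $v'$ belong to a fixed finite list of polynomial fields, $\|v''\|_r\le2$, and $\|v''\|_{r-1}\le\eta/(2C_r)$. Then $\|Lv''\|_r\le\eta$. By $(S_2)$ and Cauchy's estimates, $L$ is bounded from $\|\cdot\|_\omega$ to $\|\cdot\|_r$, so $\|L^kv'\|_r\le C'\eta^k$. Therefore the operator norms satisfy
\[\|L^k\|_r\le C'\eta^k+\eta\|L^{k-1}\|_r\;,\qquad\text{and so}\qquad\|L^k\|_r=O((k+1)\eta^k)\;.\]

This holds for every large $r$, so we may use it for $r-1$. The norm $|v|=\sup_{k\ge0}(2\eta)^{-k}\|L^kv\|_{r-1}$ is equivalent to $\|\cdot\|_{r-1}$, and $|Lv|\le2\eta|v|$. Let $\theta>0$ be small. By \eqref{quad} and \eqref{top}, near $0$ the map $\mathcal R$ multiplies the norm $|v|+\theta\|D^rv\|_\infty$ by at most $3\eta$.\qed

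\section{Emergence of the machine (Proof of Prop. \ref{emergence})}
Let $A$ be the constant of the driver, and choose $\eta$ with $3\eta\sigma^A<1$. Take the self-simulation of Proposition \ref{selfsim}, and $r$ as in Proposition \ref{contraction}. Let $v$ be small and independent of the room. The error $v^k=\mathcal R^kv$ is $2^k$-periodic in the room.

By \eqref{renorm}, one step of an orbit of $v^{k+1}$ along $e$ \emph{expands} into an orbit of $v^k$ along $w_e$. The maps involved are $C^1$-close to the $\iota_{e,t}$, so they are $\frac23$-Lipschitz.

\paragraph{The wandering rectangle.} Use the strings $I,I'$ of $(S_5)$ in the inputs $\mathbf m_k$, and put
\[W_0=p_\bot((-1,1))\times p_{\mathbf m_0\bot}((-1,1))\;.\]
Consider an orbit of $v^k$ which starts at $\vbegin$, in room $0$, at a point $(p_\bot(\xi),p_{\mathbf m_k\bot}(\xi'))$ with $|\xi|,|\xi'|\le2$. At each edge of the driver, the error moves the remainders by at most $C\sigma^{Ak}\|v^k\|_r$. A transition and its cleaning take $O(k+1)$ edges, and cleaning brings the remainders back into $(-1,1)$. By the choice of $\eta$, the quantity $(k+1)\sigma^{Ak}\|v^k\|_r$ is small, uniformly in $k$. So the remainders stay in $[-3,3]$, and the orbit follows the whole computation of the driver.

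It then follows $w_*$. By $(S_5)$ it ends at the image, under $\psi^{v^k}_{(\vbegin,0)}$, of a starting point of the same kind for $k+1$. Call this finite orbit $O_k$. The orbit of a point of $W_0$ is the concatenation, over $k\ge0$, of the $k$-fold expansions of the $O_k$. Its path does not depend on the point. It stays away from the boundaries of the domains by $(S_2)$. During the expansion of $O_k$, the images of $W_0$ have diameter $O((2/3)^k)$.

Fix one point of $W_0$. From $O_j$ on, its orbit is the $j$-fold expansion of an orbit of $v^j$, whose steps we call \emph{steps of level $j$}.

\paragraph{Rooms are separated.} \emph{There is $\theta>0$ with the following property. Consider two times after the start of $O_j$ at which the points are at distance less than $\theta^{j+1}$ in $\mathcal X$. If a step of level $j$ starts at the first time, then one starts at the second time, in the same room modulo $2^j$.}

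We show by induction on $i\le j$ that steps of level $i$ start at both times, at the same vertex of $\U$, in the same room modulo $2^i$, and from points at distance less than $\theta^{j+1-i}$. This is clear for $i=0$. Assume it for some $i<j$. The first point starts an expansion, so the vertex is $\home$. By compactness, the disjointness in $(S_3)$ holds with a definite gap, which persists under perturbation. So, for $\theta$ small, the second point starts an expansion of the same edge of $\U'$. The rooms of level $i+1$ then agree modulo $2^{i+1}$. The two perturbed charts coincide by periodicity, and their inverse is $\theta^{-1}$-Lipschitz. This completes the induction.

\paragraph{Durations are comparable.} For an edge $e$ of $\U$, let $N_m(e)$ be the total length of the $m$-fold expansions of its lifts in $2^m$ consecutive rooms. By periodicity, $N_{m+1}(e)$ is the sum of $N_m$ over the edges of $w_{(e,0)}w_{(e,1)}$. Let $N_m$ be the maximum of $N_m(e)$ over all edges, let $N'_m$ be the maximum over $F$, and put $\bar w=\max|w_e|$. By $(S_4)$,
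\[4tN'_m\le N_{m+1}(e)\le2\bar wN'_m+2tN_m\;.\]
So $N_{m+1}/N'_{m+1}\le\bar w/(2t)+N_m/(2N'_m)$, and this ratio is bounded. It follows that $N_m(e)\ge cN_m$ for all $e$ and $m$, with $c>0$. Also $N_m$ is non-decreasing.

\paragraph{Counting.} The expansion of a step in room $s$ stays at a bounded distance from room $s/2$. Summing a geometric series, we find an integer $D$ with the following property. If $\lfloor s/2^m\rfloor=i$, the $m$-fold expansion of a step in room $s$ stays in the \emph{window} $[i-D,i+D]$. Let $\mathcal J_j$ be the set of multiples of $3D$ in $[3D,2^j-3D]$. Their windows are disjoint modulo $2^j$.

Fix $j$ large and a non-empty set $\omega\subset\mathcal J_j$. Let $k=2^m$ tend to infinity with $(j_m,\omega_m)=(j,\omega)$. We count the steps of level $j$ up to the end of $O_k$.

One wait in $O_k$ uses $O(k2^k)$ edges. It uses some fixed edge at least $k2^k$ times, because each cleaning sweeps over $k$ in unary. So, for each $i\in\omega$, the waits in the $2^{k-j}$ corresponding rooms produce between $ck2^kN_{k-j}$ and $Ck2^kN_{k-j}$ steps of level $j$, all in the window of $i$. The rest of $O_k$ and the earlier $O_{k'}$ produce at most $2^jk^{O(1)}2^{k/2}N_{k-j}$ steps, since earlier waits occur only for $k'\le k/2$. This is negligible.

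A step of level $j$ lasts between $1$ and $\bar w^j$ units of time. Consider the times, up to the end of $O_k$, at which a step of level $j$ starts in the window of $i$ modulo $2^j$. Their frequency is at least $c'(2\bar w)^{-j}$ if $i\in\omega$, with $c'>0$ independent of $j$. It tends to $0$ if $i\in\mathcal J_j\setminus\omega$.

Let $\mu_\omega$ be an accumulation point of the empirical measures at the ends of these $O_k$. Let $K_i$ be the set of all points of the orbit at which a step of level $j$ starts in the window of $i$ modulo $2^j$, and put $\phi_i=\max(0,\theta^{j+1}-\mathrm{dist}(\cdot,K_i))$. By the separation of rooms,
\[\int\phi_i\,d\mu_\omega\ge c'\theta\Big(\frac\theta{2\bar w}\Big)^j\quad\text{if }i\in\omega,\qquad\int\phi_i\,d\mu_\omega=0\quad\text{if }i\in\mathcal J_j\setminus\omega\;.\]
We obtain $2^{|\mathcal J_j|}-1$ accumulation points at mutual distances at least $c'\theta(\theta/2\bar w)^j$, and $|\mathcal J_j|\ge2^j/(3D)-2$. As this holds for every large $j$, the proposition follows with any positive $\beta_0<\log2/\log(2\bar w/\theta)$.\qed

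\section{Proof that Proposition \ref{emergence} implies main Theorem \ref{main}}\label{embedding}
\paragraph{The map $f_0$.} Let $d=\dim M$. In a chart of $M$, place disjoint rescaled copies of $[-20,20]^2\times[-1,1]^{d-2}$, one for each vertex of $\U$. Enlarge slightly the rectangles $D_e\cap\R^2$ to rectangles $\Delta_e$, keeping the disjointness of the domains and of the images. For a small $\nu>0$, map $\Delta_e\times[-1,1]^{d-2}$ from the box of the source of $e$ to the box of its target by
\[(z,\zeta)\mapsto(g_e(z),\nu A_e\zeta)\;.\]
If $d\ge3$, we choose $A_e=\mathrm{diag}(\pm1,1,\dots,1)$ so that this map preserves the orientation.

These are embeddings of finitely many disjoint balls, with disjoint images. By the isotopy theorem for discs \cite[Ch.~8, \S3]{Hi76}, they extend to a $C^\infty$-diffeomorphism $f_0$ isotopic to the identity. On a non-orientable surface, that theorem needs no condition on orientations.

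\paragraph{Reduction to the plane.} Put $r_0=r+1$, and let $f$ be $\varepsilon$-close to $f_0$ in $C^{r_0}$. If $d=2$, then $f$ directly defines a small error $v$, and we take $W=W_0$.

If $d\ge3$, we use a graph transform. Let $h=(h_u)$ be a $C^{r+1}$-small family of maps $[-20,20]^2\to\R^{d-2}$. For $e\colon u\to u'$, the image under $f$ of the graph of $h_u|\Delta_e$ contains the graph of a function over a fixed neighborhood of $g_e(D_e\cap\R^2)$. Multiply this function by a fixed cut-off equal to $1$ near that set, and sum over the edges entering $u'$. The cut-offs are taken with disjoint supports.

The new family has $C^{r+1}$-norm at most $C_r(\nu\|h\|_{r+1}+\varepsilon)$. So, for $\nu$ small and then $\varepsilon$ small, the transform preserves a $C^{r+1}$-ball of radius $O(\varepsilon)$, and it contracts the $C^0$-distance. Its iterates converge to a family $h$ with $\|h\|_r=O(\varepsilon)$, such that $f$ maps the graph of $h_u$ over $D_e\cap\R^2$ into the graph of $h_{u'}$. In the coordinate $z$ this map is $g_e^v$, where $v$ is independent of the room and $\|v\|_r=O(\varepsilon)$. So Proposition \ref{emergence} applies.

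Call $|\zeta-h_u(z)|$ the \emph{height} of $(z,\zeta)$, and put $\pi(z,\zeta)=z$. Over $D_e$, the map $f$ multiplies heights by at most $2\nu$, and $\pi\circ f$ differs from $g_e^v\circ\pi$ by at most the height. Let $\Gamma\ge1$ bound $\|(Dg^v_e)^{-1}\|$. We may assume $4\nu\Gamma<1$. Let $G_t$ be the time-$t$ map of $v$ on $W_0$.

Take a point $x$ of small height $h_0$, with $z_0=\pi(x)$ near the center of $W_0$. By induction, $\pi(f^t(x))=G_t(z_t)$ with $z_t\in W_0$ and
\[|z_{t+1}-z_t|\le\Gamma^{t+1}(2\nu)^th_0\le\Gamma2^{-t}h_0\;.\]
Such points $x$ form an open set $W$. Their heights tend to $0$ uniformly, and their projections lie in $G_t(W_0)$. So $\mathrm{diam}\,f^t(W)\to0$. The box of $\vbegin$ is never visited again, so the sets $f^t(W)$ are pairwise disjoint. This is $(1)$.

\paragraph{Conclusion.} The graphs embed $\mathcal X$ in $M$ in a bi-Lipschitz way, which changes $W_1$ by a bounded factor. Moreover $W_1(\mathsf e_n(x),\mathsf e_n(x'))\to0$ for all $x,x'\in W$. So Proposition \ref{emergence} gives $(2)$ for every $\beta<\beta_0$.

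Let $\mu_1,\dots,\mu_N$ be as in the definition of $\mathcal E(f,\epsilon)$, and let $\mu$ be an accumulation point of $\mathsf e_n(x)$ for $x\in W$. Along a subsequence, $\mathsf e_n$ converges to $\mu$ on the whole of $W$. Therefore
\[\leb(W)\cdot\min_iW_1(\mu,\mu_i)\le\epsilon\;.\]
Accumulation points at mutual distances $\ge3\epsilon/\leb(W)$ thus require distinct measures $\mu_i$. This gives $(3)$ for every $\beta<\beta_0$.\qed

\end{document}
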